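\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[Birational automorphism groups of rigid Fano varieties]{Finiteness of presentations for birational automorphism groups of rigid Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the group of birational automorphisms of a birationally rigid complex Fano variety is either uncountable or finitely presented, and that only finitely many countable groups arise in this way in each dimension.
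\end{abstract}

\maketitle

\section{Introduction.}
\label{section:introduction}

Let $V\subset\PP^4$ be a general quartic 3-fold with one ordinary double point $O$. The projection from $O$ has degree two, so it defines a birational involution of $V$. There are $24$ lines on $V$ through $O$. The projection from any of them is a fibration into plane cubics with a section given by $O$, and the reflection in this section is another birational involution. A.\,Pukhlikov proved in \cite{Pu89} that these $25$ involutions generate their free product, and that this free product has finite index in $\Bir(V)$. In particular, the group $\Bir(V)$ is finitely presented.

The answer is different for a general intersection of a quadric and a cubic in $\PP^5$. Every line on this 3-fold defines a birational involution, and the lines form a curve. Its group of birational automorphisms is therefore uncountable (see \cite{IsPu96}).

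Both 3-folds are birationally rigid. Let us recall what this means. All varieties below are projective and defined over $\CC$, unless another field is named. Let $X$ be a Fano variety of dimension $n\geqslant 2$ with $\QQ$-factorial terminal singularities and Picard rank one. It is called \emph{birationally solid} if it is not birational to a Mori fibre space over a base of positive dimension. In this case, the number of isomorphism classes of Mori fibre spaces birational to $X$ is called the \emph{pliability} of $X$. A birationally solid variety of pliability one is called \emph{birationally rigid}.

A proof of birational rigidity usually produces generators of $\Bir(X)$, and very often there are finitely many of them (see, for instance, \cite{CPR}). The relations are harder to find. They have been computed family by family, using the geometry of the particular involutions (see \cite{Ma86}, \cite{Pu89}, \cite{IsPu96}, \cite{Sh08}). These computations raise a general question: can the group $\Bir(X)$ of a birationally rigid variety be countable without being finitely presented? Over $\QQ$ it can. Indeed, Yu.\,Manin's presentation in \cite{Ma86} shows that a minimal smooth cubic surface with a rational point has a countable group of birational automorphisms that is not even finitely generated. Over $\CC$, to our knowledge, the answer was not known even for 3-folds. We settle the question in every dimension.

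\begin{theorem}
\label{theorem:presentation}
Let $X$ be a birationally rigid Fano variety. If the group $\Bir(X)$ is countable, then it is finitely presented. Moreover, it is then of type\footnote{A group is of type $F_\infty$ if it has a classifying space with finitely many cells in each dimension.} $F_\infty$ and has finitely many conjugacy classes of finite subgroups.
\end{theorem}

The size of the presentation depends only on the dimension, which gives the following result.

\begin{theorem}
\label{theorem:finitely-many}
For every $n$, only finitely many countable groups, up to isomorphism, occur as $\Bir(X)$ for a birationally rigid Fano variety $X$ of dimension $n$.
\end{theorem}

We prove Theorem~\ref{theorem:presentation} more generally for birationally solid varieties of finite pliability, and Theorem~\ref{theorem:finitely-many} for those of bounded pliability. There is also a statement that includes the uncountable groups. For $g\in\Bir(X)$, define the rational number $\deg(g)$ by requiring that the proper transform under $g^{-1}$ of a very ample linear system $|-mK_X|$ be $\QQ$-linearly equivalent to $-m\deg(g)K_X$.

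\begin{theorem}
\label{theorem:bounded}
For every $n$, there is a number $c$ with the following property. If $X$ is a birationally rigid Fano variety of dimension $n$, then $\Bir(X)$ is generated by its elements of degree at most $c$, and the relations $g_1g_2=g_3$ that hold among these elements are defining relations.
\end{theorem}

All three theorems are derived from the next one, which needs neither rigidity nor countability.

\begin{theorem}
\label{theorem:complex}
For every $n$, there is a number $N$ with the following property. If $X$ is a birationally solid Fano variety of dimension $n$, then $\Bir(X)$ acts on a contractible simplicial complex $\Sigma$ such that
\begin{itemize}
\item the dimension of $\Sigma$ is less than $N$;
\item the stabilizer of every simplex has order at most $N$;
\item the fixed locus of every finite subgroup is nonempty and contractible.
\end{itemize}
If $\Bir(X)$ is countable and $X$ has finite pliability, then there are finitely many orbits of simplices.
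\end{theorem}

A torsion-free subgroup of $\Bir(X)$ acts freely on $\Sigma$, so its cohomological dimension is less than $N$. In particular, the ranks of free abelian subgroups of $\Bir(X)$ are bounded in terms of $n$. We also obtain the following application.

\begin{proposition}
\label{proposition:real}
Let $X$ be a birationally rigid Fano variety such that $\Bir(X)$ is countable. Up to birational equivalence over $\RR$, there are finitely many real varieties whose complexification is birational to $X$.
\end{proposition}

The closest general results come from the Sarkisov program of \cite{Co95} and \cite{HaMc13}. The relations among Sarkisov links were described by A.-S.\,Kaloghiros in \cite{Ka13}, and by J.\,Blanc, S.\,Lamy, and S.\,Zimmermann in \cite{BLZ21}. The latter paper presents the groupoid of birational maps between Mori fibre spaces in terms of weak Fano models, and applies C.\,Birkar's boundedness theorem to these models. Higher syzygies were studied by Y.\,He in \cite{He}. Finite generation alone follows quickly from the Sarkisov program and boundedness, and one could approach finite presentation by bounding the relations in \cite{BLZ21}. The use of boundedness to control finite subgroups is due to Yu.\,Prokhorov and C.\,Shramov (see \cite{PrSh16}).

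Our proof does not use links. To each Mori fibre space birational to $X$, we attach the set of mobile boundaries whose degree is smallest on that model. These sets are convex, and $\Sigma$ is their nerve. This is the classical construction of Dirichlet domains, which was used for the plane Cremona group by A.\,Lonjou in \cite{Lo19} and for groups acting on convex cones by E.\,Looijenga in \cite{Loo14}. The main point is that any collection of domains with a common point comes from a single weak Fano variety.

In Section~\ref{section:degrees}, we prove the form of the Noether--Fano inequality that we need. In Section~\ref{section:weak-Fano}, we construct the weak Fano varieties and obtain uniform bounds. Theorem~\ref{theorem:complex} is proved in Section~\ref{section:complex}, and the remaining results are deduced from it in Section~\ref{section:relations}.

\section{Degrees of mobile boundaries.}
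\label{section:degrees}

We begin with the two results on which the paper depends. The first is the standard form of \cite[Theorem~1.1]{Bi21} for canonical weak Fano varieties and their anticanonical models.

\begin{theorem}
\label{theorem:BAB}
For every $n$, there are positive integers $r$ and $d$ such that the following holds for every $n$-dimensional variety $Z$ with canonical singularities and nef and big $-K_Z$.
\begin{itemize}
\item The variety $Z$ has a projective embedding of degree at most $d$.
\item The divisor $-rK_Z$ is Cartier, and $(-rK_Z)^n\leqslant d$.
\item If $-K_Z$ is ample, then $-rK_Z$ is very ample.
\end{itemize}
\end{theorem}

The second consists of Corollaries~1.3.3, 1.4.2, and 1.4.3 in \cite{BCHM}.

\begin{theorem}
\label{theorem:MMP}
The following assertions hold.
\begin{enumerate}
\item Let $W$ be a smooth variety such that $K_W$ is not pseudoeffective, and let $H$ be an ample $\QQ$-divisor on $W$. The minimal model program with scaling of $H$ ends with a Mori fibre space $Y\to S$. If $t>0$ is the last scaling number, then $K_Y+tH_Y$ is numerically trivial over $S$, and $K_W+tH$ is pseudoeffective.
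\item Let $(Z,\Theta)$ be a $\QQ$-factorial klt pair such that $\Theta$ is big and $K_Z+\Theta$ is pseudoeffective. Then some $(K_Z+\Theta)$-minimal model program ends with a model on which this divisor is nef.
\item Let $(Y,\Theta)$ be a klt pair. Any finite set of exceptional divisors over $Y$ with nonpositive discrepancies is the set of exceptional divisors of a projective birational morphism $Z\to Y$ with $\QQ$-factorial $Z$.
\end{enumerate}
\end{theorem}

From now on, $X$ is a birationally solid Fano variety of dimension $n$, we put $G=\Bir(X)$, and $r$ and $d$ are as in Theorem~\ref{theorem:BAB}.

A \emph{model} is a normal variety together with a birational map to $X$. Two models are identified if the induced map between them is an isomorphism. The group $G$ acts on the set of models. The stabilizer of a model $Y$ is $\Aut(Y)$, and its orbit consists of all models that are isomorphic to $Y$ as abstract varieties. A \emph{Mori model} is a model that is a Fano variety with $\QQ$-factorial terminal singularities and Picard rank one. Since $X$ is birationally solid, the variety $Y$ in Theorem~\ref{theorem:MMP}(1) is a Mori model whenever $W$ is a smooth model.

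Let $I$ be the set of linear systems on $X$ that have no fixed components and map $X$ birationally onto its image. By a \emph{mobile boundary}, we mean a finite formal sum
$$
\cB=\sum_j b_j\cM_j,\qquad \cM_j\in I,\quad b_j\in\RR_{\geqslant 0},\quad \sum_j b_j=1.
$$
Its proper transform on a model $Y$ is denoted by $\cB_Y$. If $Y$ is a Mori model, then there is a unique positive number $\mu_Y(\cB)$ such that
$$
\cB_Y\sim_{\RR}-\mu_Y(\cB)K_Y.
$$
The function $\mu_Y$ is affine, and $\mu_{gY}(g\cB)=\mu_Y(\cB)$ for all $g\in G$. We say that $Y$ is \emph{optimal} for $\cB$ if $\mu_Y(\cB)\leqslant\mu_{Y'}(\cB)$ for every Mori model $Y'$. The mobile boundaries for which a given $Y$ is optimal form a convex set.

For a finite subset $J\subset I$ and a Mori model $Y$, put
$$
v_J(Y)=\big(\mu_Y(\cM)\big)_{\cM\in J}\in\RR^J.
$$
We order $\RR^J$ coordinatewise.

\begin{lemma}
\label{lemma:Dickson}
The set of all vectors $v_J(Y)$ has finitely many minimal elements. Every mobile boundary has an optimal Mori model.
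\end{lemma}

\begin{proof}
For $\cM\in I$, we have
$$
\mu_Y(\cM)=r\,\frac{\cM_Y\cdot(-rK_Y)^{n-1}}{(-rK_Y)^n}\in\frac{1}{d!}\,\ZZ_{>0}.
$$
By Dickson's lemma, a subset of $\ZZ_{>0}^J$ has finitely many minimal elements, and each of its elements is greater than or equal to one of them. This gives both assertions.
\end{proof}

\begin{lemma}
\label{lemma:vertex}
Every Mori model $Y$ is optimal for the linear system $\cH^Y\in I$ given by $|-rK_Y|$.
\end{lemma}

\begin{proof}
Let $Y'$ be a Mori model, and let $W$ be a smooth model that dominates $Y$ and $Y'$. Since $Y$ has terminal singularities, $K_W+\frac1r\cH^Y_W$ is $\QQ$-linearly equivalent to an effective divisor. Pushing it forward to $Y'$, we get $\mu_{Y'}(\cH^Y)\geqslant r=\mu_Y(\cH^Y)$.
\end{proof}

The next lemma is a version of the Noether--Fano inequality (cf.\ \cite{Co95}). We will repeatedly use the fact that two $\RR$-linearly equivalent divisors that are exceptional for the same birational morphism are equal. This follows from the negativity lemma \cite[Lemma~3.39]{KoMo98}.

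\begin{lemma}
\label{lemma:Noether-Fano}
Suppose that $Y$ is optimal for $\cB$, and put $\mu=\mu_Y(\cB)$. Let $p\colon W\to Y$ be a resolution on which all the linear systems occurring in $\cB$ are free. Then
$$
K_W+\frac{1}{\mu}\cB_W\sim_{\RR}E,
$$
where $E$ is effective and $p$-exceptional.
\end{lemma}

\begin{proof}
By the definition of $\mu$, the equivalence holds for a unique $p$-exceptional divisor $E$. Let us first show that $E$ is pseudoeffective.

Take a $\QQ$-divisor $H$ on $W$ such that $H-\cB_W$ is ample. Then $H$ is ample, because $\cB_W$ is nef. Theorem~\ref{theorem:MMP}(1) gives a Mori model $Y'$ and a number $t>0$ such that $K_{Y'}+tH_{Y'}\equiv 0$ and $K_W+tH$ is pseudoeffective. The divisor $H_{Y'}-\cB_{Y'}$ is big, so that
$$
\mu\leqslant\mu_{Y'}(\cB)\leqslant\frac1t.
$$
Hence, $K_W+\frac1\mu H$ is pseudoeffective. Letting the class of $H$ tend to that of $\cB_W$, we see that $E$ is pseudoeffective.

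Now fix an ample divisor $A$ on $W$, and put $A'=p^*p_*A$. For every $\epsilon>0$, the divisor $E+\epsilon A$ is big, so it is $\RR$-linearly equivalent to an effective divisor $D_\epsilon$. The divisor $D'_\epsilon=p^*p_*D_\epsilon$ is effective, and $D'_\epsilon\sim_{\RR}\epsilon A'$. Its degree with respect to $A$ tends to zero with $\epsilon$, and therefore so do all its coefficients. On the other hand,
$$
E+\epsilon(A-A')=D_\epsilon-D'_\epsilon,
$$
because the two sides are $p$-exceptional and $\RR$-linearly equivalent. Thus $E\geqslant-D'_\epsilon-\epsilon(A-A')$, and in the limit we get $E\geqslant 0$.
\end{proof}

\section{Weak Fano models.}
\label{section:weak-Fano}

In this section, we bound the number of Mori models that are optimal for one mobile boundary, and the degrees of the maps between them. As usual, a birational map is called a \emph{contraction} if its inverse contracts no divisors.

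\begin{proposition}
\label{proposition:weak-Fano}
Let $Y_1,\ldots,Y_k$ be Mori models that are optimal for the same mobile boundary $\cB$. Then there is a $\QQ$-factorial model $Z$ with canonical singularities such that $-K_Z$ is nef and big, and all the maps $Z\dashrightarrow Y_i$ are contractions.
\end{proposition}

\begin{proof}
Write $\cB=\sum b_j\cM_j$ with $b_j>0$, and let $\mu$ be the common value of the numbers $\mu_{Y_i}(\cB)$. Choose a smooth model $W$ with morphisms $p_i\colon W\to Y_i$ on which all the systems $\cM_j$ are free. Take $m$ general members of each $\cM_j$ on $W$, give them the coefficient $b_j/(m\mu)$, and let $\Theta$ be the resulting sum. Then $\Theta\sim_{\RR}\frac1\mu\cB_W$. By Bertini's theorem, the support of $\Theta$ has simple normal crossings. Its components are big, so none of them is $p_i$-exceptional. We take $m$ so large that all coefficients of $\Theta$ are less than $\frac12$. Then $(W,\Theta)$ is canonical by \cite[Corollary~2.31]{KoMo98}.

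By Lemma~\ref{lemma:Noether-Fano}, we have
$$
K_W+\Theta=p_i^*\big(K_{Y_i}+p_{i*}\Theta\big)+E_i,\qquad K_{Y_i}+p_{i*}\Theta\sim_{\RR}0,
$$
where $E_i$ is effective and $p_i$-exceptional. In particular, the pair $(Y_1,p_{1*}\Theta)$ is canonical and klt. Since $E_i\sim_{\RR}E_1$, the effective divisor $p_{1*}E_i$ is $\RR$-linearly trivial, so it is zero. Hence, $E_i$ is $p_1$-exceptional, and $E_i=E_1$. Denote this common divisor by $E$.

The $p_1$-exceptional prime divisors that do not occur in $E$ have discrepancy zero with respect to $(Y_1,p_{1*}\Theta)$. Let $Z'\to Y_1$ extract exactly these divisors, as in Theorem~\ref{theorem:MMP}(3). Then the prime divisors of $Z'$ are exactly the prime divisors of $W$ that do not occur in $E$. Since $E$ is $p_i$-exceptional for every $i$, all the maps $Z'\dashrightarrow Y_i$ are contractions.

Let $\Theta'$ be the proper transform of $\Theta$ on $Z'$. It is big, the pair $(Z',\Theta')$ is canonical and klt, and $K_{Z'}+\Theta'\sim_{\RR}0$. For small $\epsilon>0$, we apply Theorem~\ref{theorem:MMP}(2) to
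$$
K_{Z'}+(1+\epsilon)\Theta'\sim_{\RR}\epsilon\Theta'.
$$
A curve contracted at any step has negative intersection with the proper transform of some $\cM_j$, so it lies in the base locus of that system. These base loci have codimension at least two. Therefore, every step is a flip, and the resulting map $Z'\dashrightarrow Z$ is an isomorphism in codimension one.

The flips are crepant for $K_{Z'}+\Theta'$. Thus, if $\Theta_Z$ is the proper transform of $\Theta'$, then $(Z,\Theta_Z)$ is canonical, and hence so is $Z$. Finally, $-K_Z\sim_{\RR}\Theta_Z$ is nef and big.
\end{proof}

We keep the notation $Y_1,\ldots,Y_k$ and $Z$. Let $W$ be a smooth model with morphisms $q\colon W\to Z$ and $p_i\colon W\to Y_i$. Choose all canonical divisors by means of one rational $n$-form, and put
$$
A=q^*(-rK_Z),\qquad H_i=p_i^*(-rK_{Y_i}),\qquad c=nd+1.
$$
The divisors $A$ and $H_i$ are Cartier, nef, and big.

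\begin{lemma}
\label{lemma:Siu}
The divisor $H_i-A$ is effective, and it contains, with coefficient at least one, every prime divisor of $Z$ that is contracted on $Y_i$. The divisor $cA-H_i$ is big.
\end{lemma}

\begin{proof}
Since $Z\dashrightarrow Y_i$ is a contraction, $H_i-A$ is $p_i$-exceptional. Its negative is $p_i$-nef, so it is effective by the negativity lemma. If a prime divisor $P$ of $Z$ is contracted on $Y_i$, then its coefficient in $H_i-A$ is $r$ times the discrepancy of $P$ over $Y_i$. This is an integer, and it is positive because $Y_i$ has terminal singularities.

Since $A$ and $H_i$ are nef and $H_i-A$ is effective, we have $A^{n-1}\cdot H_i\leqslant H_i^n\leqslant d$. We also have $A^n\geqslant 1$. Therefore,
$$
(cA)^n>n\,(cA)^{n-1}\cdot H_i,
$$
and $cA-H_i$ is big by Siu's criterion \cite[Theorem~2.2.15]{La04}.
\end{proof}

We regard every Mori model $Y$ as a subvariety of $\PP=\PP^{d+n-1}$ embedded by $|-rK_Y|$. This is possible because a nondegenerate $n$-fold of degree at most $d$ has codimension at most $d-1$. Degrees in $\PP\times\PP$ are taken with respect to the Segre embedding.

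\begin{corollary}
\label{corollary:degree}
If $Y_1$ and $Y_2$ are optimal for the same mobile boundary, then $\mu_{Y_1}(\cH^{Y_2})\leqslant cr$, and the graph of the map $Y_1\dashrightarrow Y_2$ has degree at most $(c+1)^nd$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lemma:Siu}, the divisor $cH_1-H_2$ is big. Pushing it forward to $Y_1$ gives the first assertion. The degree of the graph is $(H_1+H_2)^n$, which is at most $(c+1)^nH_1^n$ by the monotonicity of the volume.
\end{proof}

The next three lemmas use Chow varieties (see \cite[Section~I.3]{Ko96}) and the following standard fact: for a morphism of schemes of finite type over $\CC$, the number of isolated points in a fibre is bounded. The constants $N_1$, $N_2$, $N_3$ below depend only on $n$.

\begin{lemma}
\label{lemma:N1}
At most $N_1$ Mori models are optimal for a given mobile boundary.
\end{lemma}

\begin{proof}
Let $Y_1,\ldots,Y_k$ be distinct optimal models, and let $Z$ be as above. Denote by $R_i$ the sum of the prime divisors of $Z$ that are contracted on $Y_i$. If $R_i=R_j$, then $Y_i\dashrightarrow Y_j$ is an isomorphism in codimension one. It then identifies the anticanonical rings, so $Y_i=Y_j$. Thus, it is enough to bound the number of the divisors $R_i$.

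Embed $Z$ in $\PP$ with hyperplane section $L$ such that $L^n\leqslant d$. A general curve section of $Z$ is smooth and irreducible, and it lies in the smooth locus of $Z$. By adjunction,
$$
-K_Z\cdot L^{n-1}\leqslant (n-1)d+2.
$$
Lemma~\ref{lemma:Siu} shows that $R_i\leqslant q_*(H_i-A)$ and that $cA-(H_i-A)$ is big. Therefore,
$$
R_i\cdot L^{n-1}\leqslant e,\qquad\text{where}\quad e=cr\big((n-1)d+2\big).
$$

We claim that $R_i$ is an isolated point of the Chow variety of divisors on $Z$. Let $R$ be an effective divisor in the same connected component. The varieties $Z$ and $Y_i$ have a common open subset whose complement in $Y_i$ has codimension at least two. Restricting to this subset, we see that the push-forward of $R$ to $Y_i$ is algebraically equivalent to zero. Being effective, it is zero. Hence, $R$ is supported on $R_i$. There are finitely many such divisors of a given degree, which proves the claim.

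The pairs $(Z,R)$, where $Z$ is an $n$-cycle in $\PP$ of degree at most $d$ and $R$ is an $(n-1)$-cycle of degree at most $e$ supported on $Z$, both effective, form a closed subset of a product of Chow varieties. This subset depends only on $n$. The $R_i$ are isolated points of one fibre of its first projection, so their number is bounded.
\end{proof}

\begin{lemma}
\label{lemma:N2}
For every Mori model $Y$, the group $\Aut(Y)$ is finite of order at most $N_2$.
\end{lemma}

\begin{proof}
The group $\Aut(Y)$ is the stabilizer of $Y$ in the projective linear group of its span, so it is a linear algebraic group. If it has positive dimension, then $Y$ is birational to $S\times\PP^1$ for a smooth variety $S$ (see \cite{Mat63}). This is a Mori fibre space over $S$, which contradicts the birational solidity of $X$. Thus, $\Aut(Y)$ is finite. The stabilizers of cycles of bounded degree in projective spaces of bounded dimension are the fibres of finitely many morphisms of finite type, so the order is bounded.
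\end{proof}

The countability of $G$ enters only through the following lemma.

\begin{lemma}
\label{lemma:N3}
Suppose that $G$ is countable, and let $Y$ and $Y'$ be Mori models. Then there are at most $N_3$ elements $g\in G$ such that $Y$ and $gY'$ are optimal for a common mobile boundary.
\end{lemma}

\begin{proof}
Consider the triples $(V,V',\Gamma)$ of irreducible $n$-dimensional varieties such that $V$ and $V'$ have degree at most $d$ in $\PP$, the variety $\Gamma\subset V\times V'$ has degree at most $(c+1)^nd$, and both projections of $\Gamma$ are birational. If $h$ and $h'$ are the two hyperplane classes on $\PP\times\PP$, then the last condition says that
$$
\Gamma\cdot h^n=\deg V,\qquad \Gamma\cdot (h')^n=\deg V'.
$$
Therefore, these triples form a locally closed subset $T$ of a product of Chow varieties, and $T$ depends only on $n$.

The fibre of $T$ over $(Y,Y')$ consists of graphs of birational maps $Y\dashrightarrow Y'$. It is countable because $G$ is. Hence, it is finite, and its cardinality is bounded in terms of $n$.

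An element $g\in G$ gives an isomorphism $gY'\cong Y'$, and it is determined by the composition $Y\dashrightarrow gY'\cong Y'$. If $Y$ and $gY'$ are optimal for a common mobile boundary, then the graph of this composition lies in the above fibre by Corollary~\ref{corollary:degree}.
\end{proof}

\section{The complex of Mori models.}
\label{section:complex}

We now prove Theorem~\ref{theorem:complex}. Let $\Sigma$ be the simplicial complex whose simplices are the nonempty sets of Mori models that are optimal for a common mobile boundary. The group $G$ acts on $\Sigma$. Every Mori model is a vertex by Lemma~\ref{lemma:vertex}. By Lemma~\ref{lemma:N1}, a simplex has at most $N_1$ vertices. By Lemma~\ref{lemma:N2}, its stabilizer then has order at most $N=N_1N_2$.

The complex $\Sigma$ need not be locally finite when $G$ is uncountable. The next lemma takes the place of local finiteness.

\begin{lemma}
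\label{lemma:finite-cover}
Let $J\subset I$ be finite. Only finitely many Mori models are optimal for some mobile boundary supported in $J$.
\end{lemma}

\begin{proof}
Since $J$ has finitely many subsets, it suffices to consider the mobile boundaries in which every element of $J$ has a positive coefficient. If $Y$ is optimal for such a boundary $\cB$, then $v_J(Y)$ is minimal among the vectors $v_J(Y')$. By Lemma~\ref{lemma:Dickson}, there are finitely many possibilities for $v_J(Y)$. Every Mori model with the same vector as $Y$ is also optimal for $\cB$, so each possibility occurs at most $N_1$ times.
\end{proof}

\begin{proposition}
\label{proposition:contractible}
For every finite subgroup $F\subset G$, the fixed locus $\Sigma^F$ is nonempty and contractible. In particular, $\Sigma$ is contractible.
\end{proposition}

\begin{proof}
A point of $\Sigma$ is fixed by $F$ if and only if its barycentric coordinates are constant on $F$-orbits. Hence, $\Sigma^F$ is itself a simplicial complex. Its vertices are the barycentres of the $F$-orbits that are simplices of $\Sigma$, and several orbits span a simplex if and only if their union is a simplex of $\Sigma$.

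Let $J\subset I$ be a nonempty finite $F$-invariant subset, and let $\Delta_J$ be the set of $F$-invariant mobile boundaries supported in $J$. It is a nonempty convex polytope. For an $F$-orbit $O$ of Mori models, put
$$
V_J(O)=\big\{\cB\in\Delta_J\ \big\vert\ \text{every model in $O$ is optimal for $\cB$}\big\}.
$$
This set is defined by nonstrict affine inequalities, so it is closed and convex. If one model in $O$ is optimal for $\cB\in\Delta_J$, then all of them are, because $\cB$ is $F$-invariant. Thus, the sets $V_J(O)$ cover $\Delta_J$ by Lemma~\ref{lemma:Dickson}. Only finitely many of them are nonempty by Lemma~\ref{lemma:finite-cover}.

Let $\Sigma_J$ be the nerve of this cover. It is a finite subcomplex of $\Sigma^F$. By the nerve theorem for closed convex sets (see \cite[Section~10]{Bj95}), it is homotopy equivalent to $\Delta_J$, so it is nonempty and contractible.

We have $\Sigma_J\subset\Sigma_{J'}$ whenever $J\subset J'$. Moreover, every simplex of $\Sigma^F$ lies in some $\Sigma_J$. Indeed, if all the models in a union of orbits are optimal for $\cB$, then they are optimal for $f\cB$ for every $f\in F$. By convexity, they are optimal for the invariant boundary
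$$
\frac{1}{|F|}\sum_{f\in F}f\cB.
$$
Consequently, every compact subset of $\Sigma^F$ lies in a contractible subcomplex. It follows that $\Sigma^F$ is connected and all its homotopy groups vanish, so it is contractible by Whitehead's theorem.
\end{proof}

Finally, the number of $G$-orbits of vertices of $\Sigma$ is the pliability of $X$. Suppose that it is a finite number $\ell$ and that $G$ is countable. Then every vertex has at most $\ell N_3$ neighbours by Lemma~\ref{lemma:N3}. Hence, there are finitely many orbits of simplices. This completes the proof of Theorem~\ref{theorem:complex}.

\section{Generators and relations.}
\label{section:relations}

We pass from the action on $\Sigma$ to a presentation by means of a theorem of A.\,Macbeath (see \cite{Mac64} or \cite[Chapter~I.8]{BrHa99}).

\begin{theorem}
\label{theorem:Macbeath}
Let a group $G$ act by homeomorphisms on a path connected and simply connected space. Let $U$ be a path connected open subset whose translates cover the space, and put
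$$
S=\big\{g\in G\ \big\vert\ U\cap gU\ne\varnothing\big\}.
$$
Then $S$ generates $G$, and the relations $s_1s_2=s_3$ that hold among the elements of $S$ are defining relations.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{theorem:presentation} and \ref{theorem:finitely-many}]
Suppose that $G$ is countable and that $X$ has finite pliability $\ell$. The rigid case is $\ell=1$.

We can choose representatives $Y_1,\ldots,Y_\ell$ of the orbits of vertices that span a connected subcomplex of $\Sigma$. Indeed, suppose that representatives of some, but not all, of the orbits have been chosen. Since $\Sigma$ is connected, some edge joins a represented orbit to an unrepresented one. A translate of this edge starts at a chosen vertex, and we add its other end.

Let $U$ be the union of the open stars of $Y_1,\ldots,Y_\ell$. It is path connected, and its translates cover $\Sigma$. We have $U\cap gU\ne\varnothing$ if and only if $Y_i$ and $gY_j$ lie in a common simplex for some $i$ and $j$. By Lemma~\ref{lemma:N3}, there are at most $\ell^2N_3$ such elements $g$. Thus, Theorem~\ref{theorem:Macbeath} presents $G$ by at most $\ell^2N_3$ generators and by relations of the form $s_1s_2=s_3$. Such a presentation is finite, and for given $n$ and $\ell$ there are only finitely many of them. This proves Theorem~\ref{theorem:finitely-many} and the first assertion of Theorem~\ref{theorem:presentation}.

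The group $G$ acts on the contractible complex $\Sigma$ with finite stabilizers and finitely many orbits of simplices. Therefore, it is of type $F_\infty$ by \cite{Br87}. By Proposition~\ref{proposition:contractible}, every finite subgroup of $G$ preserves a simplex. Hence, it is conjugate to a subgroup of one of finitely many finite groups.
\end{proof}

To prove Theorem~\ref{theorem:bounded}, we need to know that the degree can always be lowered along an edge.

\begin{lemma}
\label{lemma:untwisting}
If a Mori model $Y$ is not optimal for a mobile boundary $\cB$, then $Y$ has a neighbour $Y'$ in $\Sigma$ such that $\mu_{Y'}(\cB)<\mu_Y(\cB)$.
\end{lemma}

\begin{proof}
Put $\cB_t=(1-t)\cH^Y+t\cB$ for $t\in[0,1]$. By Lemma~\ref{lemma:vertex}, there is a largest $t_0$ such that $Y$ is optimal for $\cB_{t_0}$, and $t_0<1$. By Lemmas~\ref{lemma:Dickson} and \ref{lemma:finite-cover}, a single model $Y'$ is optimal for $\cB_t$ along a sequence of values $t>t_0$ tending to $t_0$. Then $Y'$ is optimal for $\cB_{t_0}$, so it is a neighbour of $Y$. The affine function $\mu_Y(\cB_t)-\mu_{Y'}(\cB_t)$ vanishes at $t_0$ and is positive at some $t>t_0$. Hence, it is positive at $t=1$.
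\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:bounded}]
Since $X$ is birationally rigid, $G$ is transitive on the vertices of $\Sigma$. We apply Theorem~\ref{theorem:Macbeath} to the open star of $X$. Then $S$ is the set of elements $g$ such that $X$ and $gX$ lie in a common simplex. For all $g\in G$, we have
$$
\deg(g)=\frac1r\,\mu_X\big(g^{-1}\cH^X\big)=\frac1r\,\mu_{gX}\big(\cH^X\big).
$$
Therefore, the elements of $S$ have degree at most $c$ by Corollary~\ref{corollary:degree}.

Let $P$ be the group with one generator $x_g$ for each $g\in G$ of degree at most $c$, and one relation $x_{g_1}x_{g_2}=x_{g_3}$ for each equality $g_1g_2=g_3$ among these elements. By Theorem~\ref{theorem:Macbeath}, the assignment $s\mapsto x_s$ for $s\in S$ extends to a homomorphism $\iota\colon G\to P$. Its composition with the natural map $P\to G$ is the identity. It remains to show that $\iota$ is surjective.

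We prove that $x_g\in\iota(G)$ by induction on $\deg(g)$. This is possible because the degrees are positive and have bounded denominators, as in the proof of Lemma~\ref{lemma:Dickson}. We may assume that $g\notin S$. Then $gX$ is not optimal for $\cH^X$, since $X$ is. By Lemma~\ref{lemma:untwisting}, the vertex $gX$ has a neighbour $hX$ with $\deg(h)<\deg(g)$. The element $s=h^{-1}g$ belongs to $S$, and $x_g=x_hx_s$ in $P$. By induction, $x_g\in\iota(G)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:real}]
Let $\widetilde G$ be the group of automorphisms of the field $\CC(X)$ that act on $\CC$ either trivially or by complex conjugation. It contains $G$ with index at most two. It acts on the set of Mori models and on $I$, and the equality $\mu_{gY}(g\cB)=\mu_Y(\cB)$ holds for all $g\in\widetilde G$. Thus, $\widetilde G$ acts on $\Sigma$ with finite stabilizers and finitely many orbits of simplices. The proof of Proposition~\ref{proposition:contractible} applies without change to its finite subgroups. Hence, $\widetilde G$ has finitely many conjugacy classes of involutions.

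If the complexification of a real variety $V$ is birational to $X$, then $\RR(V)$ is the fixed field of an involution in $\widetilde G$. Conjugate involutions have fixed fields that are isomorphic over $\RR$, which proves the assertion.
\end{proof}

\begin{remark}
All our constants are derived from the numbers $r$ and $d$ in Theorem~\ref{theorem:BAB}, and we have not estimated them. In particular, the proof does not list the groups in Theorem~\ref{theorem:finitely-many}, even for $n=3$.
\end{remark}

\end{document}
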